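\documentclass[11pt,a4paper]{amsart}

\usepackage[a4paper,top=2cm,bottom=2cm,left=2cm,right=2cm]{geometry}
\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{oss}{Remark}[section]

\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\sh}{sh}
\newcommand{\RHom}{R\mathcal{H}om}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\DR}{\mathrm{DR}}
\newcommand{\co}{\mathbb{C}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\IO}{I\Omega}
\newcommand{\St}{\mathbf{S}}
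\newcommand{\oS}{\overline{S}}
\newcommand{\tS}{\widetilde{S}}

\title{Salamon's relation for singular symplectic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a projective symplectic variety of dimension $2n$ with arbitrary singularities. We attach to each symplectic leaf of $X$ a rational combination of local systems with finite monodromy. We prove that the intersection Betti numbers of $X$, corrected by those of the leaf closures with these coefficients, satisfy the linear relation found by Salamon for compact hyperk\"ahler manifolds. When the singularities are isolated, this says that the signed second moment of the intersection Betti numbers is $n/3$ times the stringy Euler number. The proof rests on a local rigidity property of the stringy $E$-function of a symplectic singularity, which also extends the relation of Galicki and Salamon from regular to arbitrary compact $3$-Sasakian manifolds.

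\smallskip
\noindent {\tiny CLASSIFICATION: 14J42, 14F43, 14E18, 53C25}
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a complex projective symplectic variety of dimension $2n$, in the sense of Beauville \cite{Be}. The subject of this paper is the linear relation
\begin{equation}\label{salamon}
\sum_{k=0}^{4n}(-1)^k\left(3(k-2n)^2-n\right)b_k=0,
\end{equation}
which Salamon \cite{Sal} proved for the Betti numbers of a smooth $X$. It is the Riemann--Roch input in Guan's bounds for hyperk\"ahler fourfolds \cite{Gu}. When $X$ is singular, \eqref{salamon} fails both for cohomology and for intersection cohomology, as a K3 surface with one node shows.

If $X$ has a symplectic resolution, one sees what is missing. The resolution is semismall \cite{Ka}, and the decomposition theorem \cite{BBD} writes its cohomology as $IH^*(X)$ plus summands supported on the closures of the singular symplectic leaves. In general there is no such resolution, and no orbifold Riemann--Roch theorem to replace it. We show that the missing summands exist all the same, provided that one allows them to have rational multiplicities.

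Let $\pi:Y\to X$ be a log resolution, with exceptional divisors $D_j$ of log discrepancies $\nu_j$. Put $D_J=\bigcap_{j\in J}D_j$ and $D_\emptyset=Y$. In the rational Grothendieck group of constructible complexes on $X$ consider the \emph{stringy class}
\begin{equation}\label{class}
\St_X=\sum_J\ [R\pi_*\co_{D_J}]\prod_{j\in J}\left(\frac1{\nu_j}-1\right).
\end{equation}
It does not depend on $\pi$, and its Euler characteristic is Batyrev's stringy Euler number $e_{st}(X)$. We write $I(\oS,L)=IC_{\oS}(L)[-\dim S]$. Our main result is the following.

\begin{thm}[\textbf{Salamon's relation}]\label{main}
Let $X$ be a projective symplectic variety of dimension $2n$. There are unique rational numbers $m_{S,L}$, almost all zero, such that
$$\St_X=\sum_{S,L}m_{S,L}\,[I(\oS,L)],$$
where $S$ runs over the symplectic leaves of $X$ and $L$ over the irreducible local systems on $S$ with finite monodromy. The numbers
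$$\tilde b_k(X)=\sum_{S,L}m_{S,L}\,\dim IH^{k-\codim S}(\oS,L)$$
satisfy
$$\sum_{k=0}^{4n}(-1)^k\left(3(k-2n)^2-n\right)\tilde b_k(X)=0.$$
\end{thm}

The open leaf contributes $ib_k(X):=\dim IH^k(X)$ to $\tilde b_k(X)$. The multiplicities along any other leaf depend only on a neighbourhood of that leaf. If $X$ has a symplectic resolution, the $\tilde b_k(X)$ are its Betti numbers. In general the multiplicities are not integers: in Section \ref{example} we meet one equal to $4/5$.

An isolated singular point contributes only in the middle degree, and the statement becomes simpler.

\begin{cor}\label{isolated}
If $X$ has isolated singularities, then
$$3\sum_{k=0}^{4n}(-1)^k(k-2n)^2\,ib_k(X)=n\,e_{st}(X).$$
If moreover $\dim X=4$, then
$$ib_4(X)+ib_3(X)+25\,ib_1(X)+\sum_{x\in X_{sing}}m_x=46+10\,ib_2(X),$$
where $m_x$ is an integer depending only on the germ $(X,x)$.
\end{cor}

The integer $m_x$ is computed in Proposition \ref{dimfour}. The local result behind these statements also applies to the cone over a compact $3$-Sasakian manifold of dimension $4n-1$. For regular $3$-Sasakian manifolds, Galicki and Salamon \cite{GS} proved that
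\begin{equation}\label{gs}
\sum_{k=1}^{n-1}k(n-k)(n-2k)\,b_{2k}=0.
\end{equation}
This is false without regularity \cite{BGM}. Theorem \ref{sasaki} gives the relation which holds in all cases, with an explicit correction coming from the exceptional Reeb orbits.

The proof of Theorem \ref{main} goes as follows. Batyrev \cite{Ba2} computed the second derivative at $y=1$ of the stringy function $E_{st}(X;y,1)$. By the decomposition theorem, this function is a combination of the Hodge polynomials of the groups $IH^*(\oS,L)$. Once it is suitably centred, its coefficients are functions $\mu_{S,L}(z)$ of $z=\log y$, with $\mu_{S,L}(0)=m_{S,L}$. For a symplectic resolution they are constant, by semismallness. In general they are not, and their second derivatives enter Batyrev's formula. The point is to show that these extra terms cancel.

We prove that they cancel at every single point of $X$ (Theorem \ref{rigid}). By a theorem of Xu, Zhuang and Guenancia \cite{XZG} we may replace $X$ by a cone on which the symplectic form has weight $\ell>0$. We lift the $\co^*$-action to a resolution, so that the stringy function acquires an equivariant parameter $t$, and we compute its restriction to the curve $y=t^{-\ell}$ in two ways. The symplectic form identifies this restriction with the local sum that we want to control. The localization formula shows that it is constant up to terms of order four.

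In the smooth case, \eqref{salamon} follows from the identity of Libgober and Wood \cite{LW} and the symplectic symmetry of the Hodge diamond. Relation \eqref{gs} comes from an index computation of LeBrun and Salamon \cite{LS}.

In the singular case, the closest earlier work is that of Fu and Menet \cite{FM}, who extended Salamon's relation to symplectic orbifolds by orbifold Riemann--Roch and used it to bound Betti numbers in dimension four. Batyrev's identity holds for arbitrary singularities, but it concerns a rational function and not cohomology groups. Tighe \cite{Ti} proved the symplectic symmetry of $IH^*(X)$ for primitive symplectic varieties with isolated singularities. We need that symmetry for arbitrary singularities and at the level of complexes, so we prove it in Section \ref{weights}. As far as we know, Theorem \ref{main} is the first form of Salamon's relation for varieties which admit no crepant resolution by an orbifold. We do not prove that the multiplicities $m_{S,L}$ are nonnegative, and so we claim no new bound on Betti numbers.

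Section 2 collects what we use on Hodge modules and stringy invariants. In Section 3 we describe the local structure of a symplectic variety and refine the class $\St_X$. In Section 4 we study weights on cones and deduce the symplectic symmetry. Section 5 contains the local rigidity theorem, and Section 6 the proof of Theorem \ref{main}. Section 7 deals with isolated singularities and $3$-Sasakian manifolds.

\section{A short review of Hodge modules and stringy invariants}

Varieties are complex and irreducible. We denote by $K(X)$ the Grothendieck group of algebraically constructible complexes of $\co$-vector spaces on $X$. It is free on the classes of the simple perverse sheaves. For a local system $L$ on a smooth subvariety $S\subset X$ we put $I(\oS,L)=IC_{\oS}(L)[-\dim S]$, and we write $I_X$ for $I(X,\qq)$. The same notation is used for the shifted Hodge module attached to a polarizable variation of Hodge structure.

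\subsection{The graded de Rham complex}
For a complex $M$ of mixed Hodge modules on $X$ set
$$\Omega^p(M)=\Gr^F_{-p}\DR(M)[p]\in D^b_{coh}(X),\qquad \IO^p_X=\Omega^p(I_X).$$
We use the following results of Saito \cite{Sai1,Sai2}; see also \cite[Section 4]{KS}.
\begin{enumerate}
\item[(H1)] If $X$ is smooth, then $\Omega^p(\qq_X)=\Omega^p_X$. The functors $\Omega^p$ commute with proper direct images and \'etale pull-backs, and satisfy the K\"unneth formula. If $X$ is projective, then $H^q(X,\Omega^p(M))=\Gr_F^pH^{p+q}(X,M)$.
\item[(H2)] If $\pi:Y\to X$ is projective and $Y$ is smooth, then $R\pi_*\qq_Y$ is a direct sum of shifted simple Hodge modules. We call them its \emph{constituents}. If $\pi$ is a resolution, then $I_X$ occurs once and the other constituents have smaller support.
\item[(H3)] Let $d=\dim X$. Then $\cH^j(\IO^p_X)=0$ if $j<0$ or $p+j>d$. If $X$ is Gorenstein, there is a natural isomorphism $\RHom(\IO_X^p,\omega_X)\cong\IO_X^{d-p}$.
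\end{enumerate}

The next lemma is a case of the uniqueness of coherent intermediate extensions \cite{AB}. Suppose that $X$ is Gorenstein and write $A^\vee=\RHom(A,\omega_X)$.

\begin{defn}
A complex $A\in D^b_{coh}(X)$ is \emph{admissible} if $\cH^j(A)=0$ for $j<0$ and $\codim\Supp\cH^j(A)\geq 2j+2$ for $j>0$.
\end{defn}

\begin{lem}\label{extension}
Let $U\subset X$ be open, with complement $W$ of codimension at least $2$. If $A$ and $B^\vee$ are admissible, then $\Hom(A,B)\to\Hom(A|_U,B|_U)$ is bijective.
\end{lem}
\begin{proof}
It is enough to show that $R\underline{\Gamma}_W\RHom(A,B)$ lies in degrees $\geq2$. We have $\RHom(A,B)=G^\vee$ with $G=A\otimes^LB^\vee$. For $i>0$, the support of $\cH^i(G)$ lies in the union of the sets $\Supp\cH^j(A)\cap\Supp\cH^{j'}(B^\vee)$ with $j+j'\geq i$. These have codimension at least $2\max(j,j')+2\geq i+2$. Hence $W_i=W\cap\Supp\cH^i(G)$ has codimension at least $i+2$ for every $i\in\zz$. Since $\omega_X$ is Cohen--Macaulay, the complex
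$$R\underline{\Gamma}_W\left((\cH^i(G)[-i])^\vee\right)=\RHom\left(\cH^i(G),R\underline{\Gamma}_{W_i}\omega_X\right)[i]$$
lies in degrees $\geq\codim W_i-i\geq2$. As $G$ is bounded above, the claim follows.
\end{proof}

\subsection{Stringy invariants}
Let $X$ have Gorenstein canonical singularities. Unless stated otherwise, $\pi:Y\to X$ is a log resolution which is functorial for smooth morphisms \cite[Theorem 3.36]{Ko}. It is projective, it is an isomorphism over $X_{reg}$, and algebraic group actions lift to it. Write $K_Y=\pi^*K_X+\sum_j(\nu_j-1)D_j$ and
$$c_J(y)=\prod_{j\in J}\left(\frac{y-1}{y^{\nu_j}-1}-1\right).$$
These functions belong to the local ring $R=\qq[y]_{(y-1)}$. We write $\chi_y(W)=E(W;y,1)$ for the specialized $E$-polynomial of a variety $W$, and likewise for a complex of mixed Hodge structures. Thus $\chi_y(W)=\sum_p(-y)^p\chi(W,\Omega_W^p)$ if $W$ is smooth and projective.

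\begin{defn}[\cite{Ba1}]
The \emph{stringy functions} of $X$ and of a point $x\in X$ are
$$E_{st}(X;y)=\sum_Jc_J(y)\chi_y(D_J),\qquad E_{st}(X,x;y)=\sum_Jc_J(y)\chi_y(D_J\cap\pi^{-1}(x)).$$
Their values at $y=1$ are the \emph{stringy Euler numbers} $e_{st}(X)$ and $e_{st}(X,x)$.
\end{defn}

\begin{thm}[\textbf{Batyrev}]\label{batyrev}
Suppose that $X$ is projective of dimension $2n$ and that $K_X$ is trivial. Then
$$\frac{d^2}{dz^2}\Big|_{z=0}\left(e^{-nz}E_{st}(X;e^z)\right)=\frac n6\,e_{st}(X).$$
\end{thm}
Indeed, by \cite[Proposition 3.4 and Theorem 3.8]{Ba2}, the first two derivatives of $E_{st}(X;y)$ at $y=1$ are $n\,e_{st}(X)$ and $(n^2-\frac56n)\,e_{st}(X)$.

\begin{oss}
The class \eqref{class} can be computed on any log resolution. By weak factorization \cite{AKMW}, it suffices to compare two resolutions related by a blow up whose centre has normal crossings with the divisor. The new strata are fibred over the strata of the centre, and their direct images have constant cohomology sheaves. The equality in $K(X)_\qq$ therefore reduces to the identity between Euler characteristics of fibres which shows that $e_{st}$ is well defined. In particular $\St_X=[Rf_*\co]$ for a crepant resolution $f$.
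\end{oss}

\section{Local structure of symplectic varieties}

A \emph{symplectic variety} is a normal variety $X$ with a symplectic form $\sigma$ on $X_{reg}$ which extends to a regular form on a resolution. By \cite{Be} and \cite{Na}, the extension property holds if and only if $X$ has rational Gorenstein singularities.

\subsection{Leaves and their covers}\label{covers}
By Kaledin \cite{Ka}, the Poisson variety $X$ has finitely many symplectic leaves. They are the connected components of the smooth parts of the iterated singular loci of $X$, and so they are compatible with \'etale maps. The normalization of the closure of a leaf is again a symplectic variety.

Let $S$ be a leaf, and take a connected finite \'etale Galois cover of $S$ with group $G$. Let $f:\tS\to\oS$ be the normalization of $\oS$ in this cover. Since leaves have even dimension, $\tS$ is \'etale in codimension one over the normalization of $\oS$. Hence it has Gorenstein canonical singularities, and it is a symplectic variety with a $G$-invariant form. If $L$ is the local system attached to a representation $\rho$ of $G$, then
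\begin{equation}\label{cover}
I(\oS,L)=(f_*I_{\tS}\otimes\rho)^G.
\end{equation}
If $\rho$ is a polarizable Hodge structure on which $G$ acts, this is an equality of Hodge modules.

\subsection{Cones}
Put $T=\co^*$. A \emph{symplectic cone of weight $\ell>0$} is an affine symplectic variety $C$ with a $T$-action such that $\co[C]=\bigoplus_{k\geq0}\co[C]_k$, $\co[C]_0=\co$ and $t^*\sigma=t^\ell\sigma$. We denote its vertex by $0$ and put $C^\circ=C\setminus\{0\}$. The following statement was conjectured by Kaledin.

\begin{thm}[{\cite[Theorem 6.2 and its corollary]{XZG}}]\label{conical}
The formal completion of a symplectic variety at any point is isomorphic to that of a symplectic cone at its vertex.
\end{thm}

\begin{cor}\label{product}
Let $x\in X$ lie on a leaf of dimension $2s$. Then $(X,x)$ has a common \'etale neighbourhood with $(\mathbb{A}^{2s}\times C,0)$, where $C$ is a symplectic cone whose vertex is its only leaf of dimension zero.
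\end{cor}
\begin{proof}
By Theorem \ref{conical} and Artin approximation \cite{Ar}, we may assume that $x$ is the vertex of a cone. If $s>0$, there are homogeneous functions $f,g$ of positive degree with $\{f,g\}(0)=1$. By homogeneity $\{f,g\}=1$ and $\deg f+\deg g=\ell$. The derivations $\{f,-\}$ and $\{g,-\}$ commute and have negative degree, so they are locally nilpotent. It follows that the coordinate ring is the polynomial ring in $f,g$ over their common kernel. This kernel is the coordinate ring of a symplectic cone of smaller dimension, and we can repeat the argument until the vertex is a leaf. Finally, the leaves of dimension zero of a cone are finite in number, hence fixed by $T$.
\end{proof}

\subsection{The refined stringy class}

\begin{defn}
A shifted simple Hodge module on $X$ is \emph{leafwise constant} if it is a shift of $I(\oS,V)$, where $S$ is a leaf and $V$ is a variation of Hodge structure on $S$ which becomes constant on a finite \'etale cover.
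\end{defn}

\begin{prop}\label{leafwise}
All the constituents of the complexes $R\pi_*\qq_{D_J}$ are leafwise constant.
\end{prop}
\begin{proof}
Let $M$ be a constituent, $x$ a point of its support and $S$ the leaf through $x$. Let $U$ be a common \'etale neighbourhood as in Corollary \ref{product}. The resolution of $U$ is pulled back both from $X$ and from $C$. Therefore every simple summand of $M|_U$ is, up to a shift, a summand of the pull-back of some $\qq_{\mathbb{A}^{2s}}\boxtimes M'$, with $M'$ simple on $C$. In particular $\Supp M$ contains a neighbourhood of $x$ in $S$. Taking $x$ general in $\Supp M$, we find that $\Supp M=\oS$.

Now take $x$ arbitrary in this leaf $S$. The module $M'$ which gives the summand through $x$ must be supported at the vertex. Thus $M|_S$ is a shifted variation of Hodge structure which is constant on an \'etale neighbourhood of each point. The fundamental group of a connected \'etale neighbourhood has image of finite index in $\pi_1(S)$, so the monodromy is finite.
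\end{proof}

If $I(\oS,V)$ is leafwise constant, each $\Gr_F^aV$ is a complex local system with finite monodromy. We define an additive map on the span of the leafwise constant modules by
$$\kappa\left(I(\oS,V)\right)=\sum_ay^{a+\frac12\dim S}\,[I(\oS,\Gr_F^aV)]\in K(X)\otimes R.$$

\begin{defn}
The \emph{refined stringy class} of $X$ is
$$\St_X(y)=\sum_Jc_J(y)\,\kappa(R\pi_*\qq_{D_J}).$$
If $\dim X=2n$, we define functions $\mu_{S,L}$, analytic near $z=0$, by
\begin{equation}\label{mu}
e^{-nz}\,\St_X(e^z)=\sum_{S,L}\mu_{S,L}(z)\,[I(\oS,L)].
\end{equation}
\end{defn}

Clearly $\St_X(1)=\St_X$. This proves the first assertion of Theorem \ref{main}, with $m_{S,L}=\mu_{S,L}(0)$.

\begin{oss}\label{etale}
The class $\St_X(y)$ commutes with \'etale pull-back. Indeed $\kappa$ and $\pi$ do. Moreover, if the sum is rewritten over the locally closed strata of $Y$, each stratum has coefficient $\prod(y-1)/(y^{\nu_j}-1)$, the product being over the branches of the divisor which contain it.
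\end{oss}

\section{Weights on cones and the symplectic symmetry}\label{weights}

In this section we prove the following result.

\begin{thm}[\textbf{Symplectic symmetry}]\label{symmetry}
Let $X$ be a symplectic variety of dimension $2n$. All the complexes $\IO_X^p$ are admissible. For $0\leq p\leq n$, the product with $\sigma^{n-p}$ on $X_{reg}$ extends uniquely to a morphism $\IO^p_X\to\IO_X^{2n-p}$, and this morphism is an isomorphism.
\end{thm}

The second assertion follows from the first, by (H3) and Lemma \ref{extension}. To prove the first we move a vanishing statement from $2n-p$ to $p$ by means of $\sigma$, as Kaledin does for symplectic resolutions \cite{Ka}. An induction through Theorem \ref{conical} and a splitting of cones like ours is also used by Liang \cite[Appendix B]{Li} to prove a support condition.

\subsection{Weights}
Let $C$ be a symplectic cone, embedded equivariantly in a vector space $E$. Let $W$ be a smooth $T$-variety with a projective equivariant map $\pi:W\to C$. The $\mathcal{D}_E$-modules underlying the perverse cohomology of $R\pi_*\qq_W$ are $T$-equivariant, and their Hodge filtrations are $T$-stable. Since $T$ is connected, the same holds for every constituent $M$, and the equivariant structure is unique. Thus $H^j(C,\Omega^p(M))$ is a finitely generated graded $\co[C]$-module. A subscript $k$ denotes the part of weight $k$.

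\begin{lem}\label{weight}
With this notation:
\begin{enumerate}[(i)]
\item as a representation of $T$, $H^*(W,\Omega^p_W)$ is the direct sum of the $H^*(C,\Omega^p(M))$ over the constituents $M$;
\item for $k\neq0$ and every $j$ there is an exact complex
$$\cdots\to H^j(C,\Omega^{p-1}(M))_k\to H^j(C,\Omega^p(M))_k\to H^j(C,\Omega^{p+1}(M))_k\to\cdots;$$
\item $H^j(C,\Omega^p(M))_k=0$ for $k<0$;
\item $\bigoplus_{p+j=i}H^j(C,\Omega^p(M))_0$ is the graded space of a natural filtration on the stalk $\cH^i(M)_0$.
\end{enumerate}
\end{lem}
\begin{proof}
The perverse filtration of $R\pi_*\qq_W$ gives a $T$-equivariant spectral sequence converging to $H^*(W,\Omega_W^p)$. It degenerates by (H2), and (i) follows.

Let $K=\Gamma(E,\DR M)$, a filtered complex which is graded by weight. Contraction with the Euler field gives an operator $\iota$ on $K$ with $\iota F_iK\subset F_{i+1}K$. By equivariance, Cartan's formula reads $d\iota+\iota d=k$ on $K_k$. Hence $\iota$ acts on the first page of the spectral sequence of $(K_k,F)$, and $d_1\iota+\iota d_1=k$ there. This proves (ii). It also shows that $K_0$ computes $H^*(C,M)$. This is the stalk of $M$ at the vertex, by the contraction lemma (see for instance \cite[Lemma 5.1]{Fe}). In particular
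\begin{equation}\label{ineq}
\sum_{p,j}\dim H^j(C,\Omega^p(M))_0\geq\dim H^*(C,M),
\end{equation}
and (iv) holds if this is an equality.

We now estimate weights on $W$, in the manner of Teleman \cite{Te}. The fixed components $F$ of $W$ are projective. Their attracting cells $W_F$ cover $W$, and can be ordered so as to filter $W$ by closed subsets. Write $\Omega^1_W|_F=\Omega^1_F\oplus P\oplus Q$, where $P$ has positive weights and $Q$ has negative weights. The rank $c$ of $Q$ is the codimension of $W_F$. The local cohomology of $\Omega_W^p$ along $W_F$ lies in degree $c$. Its direct image on $F$ has, in each weight, a finite filtration whose graded object is the corresponding weight space of
$$\Omega_W^p|_F\otimes\Sym P\otimes\Sym Q^\vee\otimes\det Q^\vee.$$
All the weights here are nonnegative, and the part of weight zero is $\Omega_F^{p-c}$. Hence $H^*(W,\Omega^p_W)$ has nonnegative weights, which gives (iii). Moreover
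$$\sum_{p,j}\dim H^j(W,\Omega_W^p)_0\leq\sum_F\dim H^*(F)=\dim H^*(W),$$
because the Bia{\l}ynicki-Birula decomposition is perfect \cite[Section 1]{HR}. Summing \eqref{ineq} over the constituents and using (i), we see that each inequality \eqref{ineq} is an equality.
\end{proof}

\subsection{Proof of Theorem \ref{symmetry}}
We prove admissibility by induction on $n$, the case $n=0$ being trivial. Near a point on a leaf of positive dimension it follows from Corollary \ref{product}, the K\"unneth formula and the inductive hypothesis. We may therefore assume that $X=C$ is a cone of weight $\ell$, and that the theorem holds on $C^\circ$. Put
$$A^{p,j}=H^j(C,\IO^p_C),\qquad B^{p,j}=H^j(C^\circ,\IO_C^p),\qquad \Lambda^{p,j}=H^j_{\{0\}}(C,\IO^p_C).$$
Since $C$ is affine and the vertex has codimension $2n$, it is enough to prove that $A^{p,j}=0$ for $j\geq n$.

Lemma \ref{weight} applies to $M=I_C$, with $W$ the resolution of $C$. The stalk of $I_C$ vanishes in degrees $\geq2n$. So $A^{p,j}$ has nonnegative weights, and $A^{p,j}_0=0$ for $p+j\geq2n$. By (H3) and graded local duality, $\Lambda^{p,j}_k$ is dual to $A^{2n-p,2n-j}_{-k}$. Thus
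\begin{equation}\label{local}
\Lambda^{p,j}_k=0\quad\text{if }k>0,\text{ or if }k=0\text{ and }p+j\leq2n.
\end{equation}

Let $p<n$, $j>p$ and $k\geq0$, and set $k'=k+(n-p)\ell>0$. By uniqueness, the isomorphism $\sigma^{n-p}$ on $C^\circ$ is homogeneous of weight $(n-p)\ell$. Together with \eqref{local} and (H3), it gives
\begin{equation}\label{vanishing}
B^{p,j}_k\cong B^{2n-p,j}_{k'}\cong A^{2n-p,j}_{k'}=0.
\end{equation}
Consider the exact sequence $\Lambda_k^{p,j}\to A_k^{p,j}\to B_k^{p,j}$. If $p+j\leq2n$, its outer terms vanish. If $p+j>2n$, its middle term vanishes by (H3). Hence $A^{p,j}=0$ for $p<n$ and $j>p$, and in particular for $p<n$ and $j\geq n$.

If $p,j\geq n$ and $(p,j)\neq(n,n)$, then $A^{p,j}=0$ by (H3). Finally, $A^{n,n}_0=0$, and for $k\neq0$ the space $A_k^{n,n}$ lies between $A_k^{n-1,n}=0$ and $A_k^{n+1,n}=0$ in the exact complex of Lemma \ref{weight}(ii). So $A^{n,n}=0$ as well. \qed

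\begin{oss}\label{equivariant}
By uniqueness, the isomorphisms of Theorem \ref{symmetry} commute with every automorphism which preserves $\sigma$. On a cone of weight $\ell$ they are homogeneous of weight $(n-p)\ell$.
\end{oss}

\section{Rigidity of the stringy class}

Let $\chi_x:K(X)\to\zz$ be the Euler characteristic of the stalk at $x$. The following local statement takes the place of semismallness.

\begin{thm}[\textbf{Local rigidity}]\label{rigid}
Let $X$ be a symplectic variety. For every $x\in X$,
$$\sum_{S,L}\mu_{S,L}(z)\,\chi_x\left(I(\oS,L)\right)=e_{st}(X,x)+O(z^4).$$
\end{thm}

By Theorem \ref{conical}, Artin approximation and Remark \ref{etale}, we may assume that $x$ is the vertex of a cone $C$ of dimension $2n$ and weight $\ell$. The torus acts on the resolution $Y$ and preserves each $D_j$. For a constituent $M$ of some $R\pi_*\qq_{D_J}$ set
$$\chi_{y,t}(M)=\sum_{p,j,k}(-1)^{p+j}\,y^pt^k\dim H^j(C,\Omega^p(M))_k.$$
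This is a Laurent polynomial in $y$ whose coefficients are rational functions of $t$. Define $\chi_{y,t}(D_J)$ in the same way from the groups $H^j(D_J,\Omega^p_{D_J})$, and put
$$\Psi(y,t)=y^{-n}\sum_Jc_J(y)\,\chi_{y,t}(D_J).$$
We shall compute $\Psi(t^{-\ell},t)$ in two ways.

\subsection{Computation by the decomposition theorem}

\begin{prop}\label{first}
For $y=t^{-\ell}$ one has $\Psi(y,t)=y^{-n}\chi_0\left(\St_C(y)\right)$, where $\chi_0$ is the Euler characteristic of the stalk at the vertex.
\end{prop}
\begin{proof}
By Lemma \ref{weight}(i), it is enough to prove that $\chi_{y,t}(M)=\chi_0(\kappa(M))$ for $y=t^{-\ell}$ and for each constituent $M$. Up to a shift, $M=I(\oS,V)$ is leafwise constant. Let $\dim S=2s$. Choose $\tS$ and $G$ as in Section \ref{covers} so that $V$ becomes a constant Hodge structure $H$ on the cover. Replacing $T$ by a finite cover does not affect the statement. After doing so, the action lifts to $\tS$ and commutes with $G$. Then $\tS$ is a symplectic cone, of the same weight as $C$.

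Put $A^{p,j}=H^j(\tS,\IO^p_{\tS})$. By \eqref{cover} and the uniqueness of the equivariant structure on $M$,
$$\chi_{y,t}(M)=\sum_ay^a\sum_{p,j,k}(-1)^{p+j}\,y^pt^k\dim\left(A_k^{p,j}\otimes\Gr_F^aH\right)^G.$$
Let $p'=2s-p$ and $k'=k+(s-p)\ell$. By Theorem \ref{symmetry} and Remark \ref{equivariant}, $A^{p,j}_k\cong A^{p',j}_{k'}$ as representations of $G$. For $y=t^{-\ell}$ we have $y^pt^k=y^st^{k'}$, and so
$$\chi_{y,t}(M)=\sum_ay^{a+s}\sum_{k'}t^{k'}\sum_{p',j}(-1)^{p'+j}\dim\left(A_{k'}^{p',j}\otimes\Gr_F^aH\right)^G.$$
Apply Lemma \ref{weight} to $I_{\tS}$; the constructions in (ii) and (iv) commute with $G$. The innermost sum vanishes for $k'\neq0$ by (ii). For $k'=0$ it equals $\chi_0(I(\oS,\Gr_F^aV))$, by (iv) and \eqref{cover}.
\end{proof}

\subsection{Computation by localization}
The second computation is an equivariant form of the identity of Libgober and Wood. The integrand below is the $\chi_y$-specialization of the elliptic class of Borisov and Libgober \cite{BL}. Put
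$$\sh(x)=e^{x/2}-e^{-x/2}=x\left(1+\frac{x^2}{24}+O(x^4)\right).$$

\begin{prop}\label{second}
There is an element $\Psi_0\in\qq[z,u^{\pm1}]$, homogeneous of degree zero, such that
$$\Psi(e^{\varepsilon z},e^{\varepsilon u})=\Psi_0(z,u)\left(1+\frac{n}{12}\,z(z+\ell u)\,\varepsilon^2\right)+O(\varepsilon^4).$$
\end{prop}
\begin{proof}
Each $\chi_{y,t}(D_J)$ lies in $\qq(t)[y]$, and each $c_J$ is regular at $y=1$. So the left hand side is a Laurent series in $\varepsilon$ with coefficients in $\qq[z,u^{\pm1}]$, and it suffices to prove the formula for general $(z,u)$.

Write $y=e^z$ and $t=e^u$. Let $x_1,\dots,x_{2n}$ be the equivariant Chern roots of $T_Y$, and let $d_j$ be the equivariant class of $D_j$. The fixed locus $Y^T$ is projective, as it lies over the vertex. We write $\int_Y$ for the equivariant integral defined by localization to $Y^T$. The Lefschetz formula \cite{Th} and adjunction give
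$$\chi_{y,t}(D_J)=\int_Y\prod_i\frac{x_i(1-ye^{-x_i})}{1-e^{-x_i}}\prod_{j\in J}\frac{1-e^{-d_j}}{1-ye^{-d_j}}.$$
We sum over $J$ using the identity
$$1+\left(\frac{y-1}{y^\nu-1}-1\right)\frac{1-e^{-d}}{1-ye^{-d}}=\frac{y-1}{y^\nu-1}\cdot\frac{1-y^\nu e^{-d}}{1-ye^{-d}},$$
and obtain
$$\Psi(e^z,e^u)=\int_Y\prod_i\frac{x_i\sh(x_i-z)}{\sh(x_i)}\prod_j\frac{\sh(d_j-\nu_jz)\sh(z)}{\sh(d_j-z)\sh(\nu_jz)}.$$
Replacing $(z,u)$ by $(\varepsilon z,\varepsilon u)$ amounts to multiplying the argument of every $\sh$ by $\varepsilon$, because $\int_Y$ lowers degrees by $2n$ and $\prod_ix_i$ has degree $2n$. The integrand then becomes
$$\prod_i(x_i-z)\prod_j\frac{d_j-\nu_jz}{\nu_j(d_j-z)}\cdot\left(1+\frac{\varepsilon^2}{24}\,\Theta+O(\varepsilon^4)\right),$$
where
\begin{align*}
\Theta&=\sum_i\left((x_i-z)^2-x_i^2\right)+\sum_j\left((d_j-\nu_jz)^2+z^2-(d_j-z)^2-\nu_j^2z^2\right)\\
&=2nz^2-2z\Big(\sum_ix_i+\sum_j(\nu_j-1)d_j\Big).
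\end{align*}
The form $\sigma^n$ is a nowhere vanishing section of weight $n\ell$ of $K_Y-\sum_j(\nu_j-1)D_j$. Hence $\sum_ix_i+\sum_j(\nu_j-1)d_j=-n\ell u$ in equivariant cohomology. It follows that $\Theta=2nz(z+\ell u)$, and this factor comes out of the integral.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
Put $z=-\ell u$ in Proposition \ref{second}. We find that $\Psi(e^z,e^{-z/\ell})$ is a constant plus $O(z^4)$. By Proposition \ref{first} and \eqref{mu}, this function is the sum in the theorem. Its value at $z=0$ is $\chi_x(\St_X)=e_{st}(X,x)$.
\end{proof}

\section{Proof of Salamon's relation}

Let $X$ be a projective symplectic variety of dimension $2n$. Let $S$ be a leaf of dimension $2s$, and $L$ a local system on $S$ with finite monodromy. In the notation of \eqref{cover} we have $IH^*(\oS,L)=(IH^*(\tS)\otimes\rho)^G$. Put
$$ih^{p,q}(\oS,L)=\dim\left(H^q(\tS,\IO^p_{\tS})\otimes\rho\right)^G,\qquad \psi_{S,L}(z)=\sum_{p,q}(-1)^{p+q}\,ih^{p,q}(\oS,L)\,e^{(p-s)z}.$$
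Theorem \ref{symmetry} for $\tS$, with Remark \ref{equivariant}, and Hodge symmetry give
\begin{equation}\label{diamond}
ih^{p,q}(\oS,L)=ih^{2s-p,q}(\oS,L)=ih^{q,p}(\oS,\overline L).
\end{equation}
In particular $\psi_{S,L}$ is an even function.

\begin{prop}\label{hodge}
One has $\displaystyle\sum_{S,L}m_{S,L}\,\psi''_{S,L}(0)=\frac n6\,e_{st}(X)$.
\end{prop}
\begin{proof}
For a leafwise constant module, \eqref{cover} and (H1) give
$$\chi_y\left(H^*(X,I(\oS,V))\right)=\sum_ay^{a+s}\,\psi_{S,\Gr_F^aV}(z),\qquad y=e^z.$$
Comparing with the definition of $\kappa$, we get
$$e^{-nz}E_{st}(X;e^z)=\sum_{S,L}\mu_{S,L}(z)\,\psi_{S,L}(z).$$
We differentiate twice at $z=0$. Since $\psi'_{S,L}(0)=0$, Theorem \ref{batyrev} yields
$$\frac n6\,e_{st}(X)=\sum_{S,L}m_{S,L}\,\psi_{S,L}''(0)+\sum_{S,L}\mu''_{S,L}(0)\,\psi_{S,L}(0).$$
The last sum is the Euler characteristic of the class $\sum\mu''_{S,L}(0)[I(\oS,L)]\in K(X)_\qq$. By Theorem \ref{rigid}, all the stalks of this class have Euler characteristic zero. The Euler characteristic of a constructible complex is the integral, with respect to Euler characteristic, of those of its stalks. Hence the last sum vanishes.
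\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Expand $(p+q-2s)^2=(p-s)^2+2(p-s)(q-s)+(q-s)^2$. By \eqref{diamond} the mixed terms cancel, and
$$\sum_k(-1)^k(k-2s)^2\dim IH^k(\oS,L)=\psi''_{S,L}(0)+\psi''_{S,\overline L}(0).$$
The class $\St_X$ comes from sheaves with rational coefficients, so $m_{S,L}=m_{S,\overline L}$. The shift by $\codim S=2n-2s$ is even and moves the middle degree $2s$ to $2n$. Proposition \ref{hodge} therefore gives
\begin{equation}\label{moment}
\sum_k(-1)^k(k-2n)^2\,\tilde b_k(X)=\frac n3\,e_{st}(X).
\end{equation}
Finally $\sum_k(-1)^k\tilde b_k(X)$ is the Euler characteristic of $\St_X$, which is $e_{st}(X)$.
\end{proof}

\section{Isolated singularities and $3$-Sasakian manifolds}

Let $x$ be an isolated singular point of a symplectic variety $X$ of dimension $2n$. We write $\mu_x$ and $m_x$ for the coefficients attached to the leaf $\{x\}$. Near $x$, all constituents other than $I_X$ are supported at $x$. Taking stalks and using Theorem \ref{rigid}, we find
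\begin{equation}\label{point}
e^{nz}\mu_x(z)=E_{st}(X,x;e^z)-\chi_{e^z}(I_{X,x}),\qquad \mu_x(z)=m_x+O(z^4).
\end{equation}
At a smooth point the same formulas hold with $\mu_x=0$. We now make them explicit.

\subsection{Exceptional orbits}
Let $C$ be a symplectic cone of dimension $2n$ and weight $\ell$. Assume that $C^\circ$ is smooth and that $T$ acts effectively. Let $\Sigma$ be the link of $C$, let $Z=[C^\circ/T]$, a projective orbifold, and put $N=n\ell$.

\begin{defn}
A \emph{sector} $F$ consists of a number $r\in(0,1)$ and a connected component of the quotient by $T$ of the fixed locus of $e^{2\pi ir}$ in $C^\circ$. Let $e^{2\pi i\lambda_1},\dots,e^{2\pi i\lambda_{2n}}$, with $\lambda_h\in[0,1)$, be the eigenvalues of $e^{-2\pi ir}$ on the tangent space of $C^\circ$ at a point over $F$. The \emph{exponent} of $F$ is
$$e(F)=Nr+\sum_h\lambda_h.$$
\end{defn}

The symplectic form groups the $\lambda_h$ into $n$ pairs $(\lambda,\lambda')$, and for each pair $\ell r+\lambda+\lambda'$ is a positive integer. Hence $e(F)$ is an integer and $e(F)\geq n$.

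\begin{lem}\label{formula}
Put $a_k=2n-2k-N$ and $w(F,p)=2p+2e(F)+1-2n-N$. Then the coefficient $\mu_0$ of the vertex satisfies
$$\mu_0(z)\sh(Nz)=\sum_{k=0}^{n-1}b_{2k}(\Sigma)\sh(a_kz)+\sh(z)\sum_F\sum_{p,q}(-1)^{p+q}h^{p,q}(F)\,e^{w(F,p)z/2}.$$
\end{lem}
\begin{proof}
The stalk of $I_C$ at the vertex is $H^i(\Sigma)$ in degrees $i<2n$, and is zero otherwise. In these degrees, $H^i(\Sigma)$ is the cokernel of the Lefschetz map $H^{i-2}(Z)\to H^i(Z)$. By the Euler sequence, its $(p,j)$-part embeds in $H^j(C^\circ,\Omega^p)_0$. This space vanishes for $p<j$ by \eqref{vanishing}. By Hodge symmetry, the stalk has only classes of type $(k,k)$. With hard Lefschetz on $Z$, this gives
$$\chi_y(I_{C,0})=\sum_{k=0}^{n-1}b_{2k}(\Sigma)\,y^k,\qquad(1-y)\chi_y(Z)=\sum_{k=0}^{n-1}b_{2k}(\Sigma)\,(y^k-y^{2n-k}).$$

The weighted blow up of the vertex is the orbifold $[(C^\circ\times\mathbb{A}^1)/T]$, where $t$ acts by $(t^{-1},t)$. Its exceptional divisor is $Z$, with log discrepancy $N$, and its twisted sectors are the sectors defined above. The McKay correspondence for pairs \cite{Ba3,Ya} expresses the stringy function as a sum over sectors. In the age, the direction normal to $Z$ is counted with weight $N$. In our case it reads
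\begin{equation}\label{mckay}
E_{st}(C,0;y)=\frac{y-1}{y^N-1}\Big(\chi_y(Z)+\sum_F\chi_y(F)\,y^{e(F)}\Big).
\end{equation}
Substituting in \eqref{point}, with $y=e^z$, we obtain
$$(1-y^N)\,y^n\mu_0(z)=\sum_{k=0}^{n-1}b_{2k}(\Sigma)\,(y^{k+N}-y^{2n-k})+(1-y)\sum_F\chi_y(F)\,y^{e(F)}.$$
It remains to divide by $-y^{n+N/2}$.
\end{proof}

\subsection{The relation of Galicki and Salamon}
Let $\Sigma$ be a compact connected $3$-Sasakian manifold of dimension $4n-1$. Its metric cone, with one of its complex structures, is a normal affine variety with a homogeneous symplectic form on the complement of the vertex. The corresponding Reeb flow is the action of the unit circle of $T$; see \cite[Chapter 13]{BG}. When this action is made effective, the weight is $\ell=1$ if $-1\in\mathrm{Sp}(1)$ acts trivially on $\Sigma$, and $\ell=2$ otherwise. The vertex is a canonical singularity because $N>0$. So the following theorem applies to $\Sigma$, and the sectors record its exceptional Reeb orbits.

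\begin{thm}[\textbf{Galicki--Salamon relation without regularity}]\label{sasaki}
Let $\Sigma$ be the link of a symplectic cone which is smooth outside its vertex. With the notation of Lemma \ref{formula},
$$\sum_{k=0}^{n-1}a_k(N^2-a_k^2)\,b_{2k}(\Sigma)=\sum_F\sum_{p,q}(-1)^{p+q}h^{p,q}(F)\left(3\,w(F,p)^2+1-N^2\right).$$
\end{thm}
\begin{proof}
Apply the functional $g\mapsto4g'''(0)-N^2g'(0)$ to the identity of Lemma \ref{formula}. It sends the left hand side to $12N\mu_0''(0)$, which is zero by \eqref{point}. It sends $\sh(az)$ to $a(a^2-N^2)$, and $\sh(z)e^{wz/2}$ to $3w^2+1-N^2$.
\end{proof}

The left hand side is $4\sum_kk(n-k)(n-2k)b_{2k}$ if $\ell=1$, and $-8\sum_kk(n^2-k^2)b_{2k}$ if $\ell=2$. In the regular case there are no sectors, and we recover \eqref{gs}.

\subsection{Fourfolds}
By a theorem of Odaka \cite{Od}, every isolated symplectic singularity is analytically isomorphic to the vertex of a symplectic cone with an effective action of weight $1$ or $2$; see \cite[Proposition 2.1]{LL} for this formulation. This is used only in the present subsection.

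\begin{prop}\label{dimfour}
Let $x$ be an isolated symplectic singularity of dimension $4$, presented as the vertex of such a cone of weight $\ell\in\{1,2\}$. Then $\mu_x$ is constant, and
$$m_x=2-\ell+\sum_{F\,:\,e(F)=2}\chi(F,\mathcal{O}_F).$$
In particular $m_x$ and $e_{st}(X,x)$ are integers.
\end{prop}
\begin{proof}
Let $g(z)$ be the right hand side of Lemma \ref{formula}. It is a Laurent polynomial in $y=e^z$. Replacing $r$ by $1-r$ and $p$ by $\dim F-p$ changes the sign of $w(F,p)$, so $g$ is odd by Serre duality. Since $e(F)\geq2$, no power of $y$ below $y^{-\ell}$ occurs in $g$.

If $\ell=1$, then $g$ is a multiple of $\sh(2z)$, and $\mu_x$ is constant. If $\ell=2$, then $g=c\sh(4z)+c'\sh(2z)$, so that $\mu_x=c+c'/(2\cosh z)$. By \eqref{point} we have $c'=0$. In both cases $-m_x$ is the coefficient of $y^{-\ell}$ in $g$, and this gives the formula.
\end{proof}

\begin{proof}[Proof of Corollary \ref{isolated}]
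We have $\tilde b_k=ib_k$ for $k\neq2n$, and $\tilde b_{2n}=ib_{2n}+\sum_xm_x$. The first formula is then \eqref{moment}. The second follows from Theorem \ref{main} for $n=2$, Poincar\'e duality and Proposition \ref{dimfour}.
\end{proof}

\subsection{A non-integral multiplicity}\label{example}
We end with a cone having non-isolated singularities, which shows that the order of vanishing in Theorem \ref{rigid} cannot be improved. Let
$$C=\{A\in\mathfrak{sp}_6\mid A^2=0,\ \operatorname{rank}A\leq2\},$$
so that $n=5$ and $\ell=1$. This is the quotient of the minimal nilpotent orbit closure of $\mathfrak{sl}_6$ by an involution. The projectivization of that orbit is a divisor of type $(1,1)$ in $\mathbb{P}^5\times\mathbb{P}^5$. The involution exchanges the factors and fixes the diagonal $\mathbb{P}^5$, with age $2$. The invariant even Betti numbers of the divisor are $1,1,2,2,3,3,2,2,1,1$. As in \eqref{mckay}, we get
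$$E_{st}(C,0;y)=\frac{1+2y^2+y^4-y^6-2y^8-y^{10}}{1-y^5},\qquad\chi_y(I_{C,0})=1+y^2+y^4.$$
The leaf of matrices of rank one has transversal singularity $\co^4/\pm1$, and its closure $\co^6/\pm1$ is rationally smooth. It therefore contributes $y^2$ to the stalk at the vertex. Subtracting the two contributions, we find
$$\mu_0(z)=\frac{(1+y^2)^2}{1+y+y^2+y^3+y^4}=\frac45+\frac{(y-1)^4}{5\,(1+y+y^2+y^3+y^4)},\qquad y=e^z.$$
The coefficients of the other two leaves are constant. Thus the vertex has multiplicity $4/5$, and the term of order four in Theorem \ref{rigid} is not zero.

\begin{thebibliography}{AKMW}

\bibitem[AKMW]{AKMW} D. Abramovich, K. Karu, K. Matsuki, J. W{\l}odarczyk, \emph{Torification and factorization of birational maps}, J. Amer. Math. Soc. 15 (2002).

\bibitem[AB]{AB} D. Arinkin, R. Bezrukavnikov, \emph{Perverse coherent sheaves}, Mosc. Math. J. 10 (2010).

\bibitem[Ar]{Ar} M. Artin, \emph{Algebraic approximation of structures over complete local rings}, Publ. Math. IH\'ES 36 (1969).

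\bibitem[Ba1]{Ba1} V. Batyrev, \emph{Stringy Hodge numbers of varieties with Gorenstein canonical singularities}, in: Integrable systems and algebraic geometry (Kobe/Kyoto, 1997), World Scientific, 1998.

\bibitem[Ba2]{Ba2} V. Batyrev, \emph{Stringy Hodge numbers and Virasoro algebra}, Math. Res. Lett. 7 (2000); arXiv:alg-geom/9711019.

\bibitem[Ba3]{Ba3} V. Batyrev, \emph{Non-Archimedean integrals and stringy Euler numbers of log-terminal pairs}, J. Eur. Math. Soc. 1 (1999).

\bibitem[Be]{Be} A. Beauville, \emph{Symplectic singularities}, Invent. Math. 139 (2000).

\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein, P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem[BL]{BL} L. Borisov, A. Libgober, \emph{Elliptic genera of singular varieties}, Duke Math. J. 116 (2003).

\bibitem[BG]{BG} C. Boyer, K. Galicki, \emph{Sasakian geometry}, Oxford University Press, 2008.

\bibitem[BGM]{BGM} C. Boyer, K. Galicki, B. Mann, \emph{A note on smooth toral reductions of spheres}, Manuscripta Math. 95 (1998).

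\bibitem[Fe]{Fe} C. Felisetti, \emph{Intersection cohomology of the moduli space of Higgs bundles on a genus 2 curve}, J. Inst. Math. Jussieu 22 (2023).

\bibitem[FM]{FM} L. Fu, G. Menet, \emph{On the Betti numbers of compact holomorphic symplectic orbifolds of dimension four}, Math. Z. 299 (2021); arXiv:2001.06643.

\bibitem[GS]{GS} K. Galicki, S. Salamon, \emph{Betti numbers of 3-Sasakian manifolds}, Geom. Dedicata 63 (1996).

\bibitem[Gu]{Gu} D. Guan, \emph{On the Betti numbers of irreducible compact hyperk\"ahler manifolds of complex dimension four}, Math. Res. Lett. 8 (2001).

\bibitem[HR]{HR} T. Hausel, F. Rodriguez Villegas, \emph{Cohomology of large semiprojective hyperk\"ahler varieties}, Ast\'erisque 370 (2015).

\bibitem[Ka]{Ka} D. Kaledin, \emph{Symplectic singularities from the Poisson point of view}, J. Reine Angew. Math. 600 (2006).

\bibitem[KS]{KS} S. Kebekus, C. Schnell, \emph{Extending holomorphic forms from the regular locus of a complex space to a resolution of singularities}, J. Amer. Math. Soc. 34 (2021).

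\bibitem[Ko]{Ko} J. Koll\'ar, \emph{Lectures on resolution of singularities}, Ann. of Math. Studies 166, Princeton University Press, 2007.

\bibitem[LS]{LS} C. LeBrun, S. Salamon, \emph{Strong rigidity of positive quaternion-K\"ahler manifolds}, Invent. Math. 118 (1994).

\bibitem[LL]{LL} D. Li, Y. Li, \emph{Isolated symplectic singularities admitting symplectic resolutions}, arXiv:2611.04630.

\bibitem[Li]{Li} S. Liang, \emph{A coherent version of geometric Satake equivalence}, arXiv:2601.07390.

\bibitem[LW]{LW} A. Libgober, J. Wood, \emph{Uniqueness of the complex structure on K\"ahler manifolds of certain homotopy types}, J. Differential Geom. 32 (1990).

\bibitem[Na]{Na} Y. Namikawa, \emph{Extension of 2-forms and symplectic varieties}, J. Reine Angew. Math. 539 (2001).

\bibitem[Od]{Od} Y. Odaka, \emph{Symplectic singularity as hyperK\"ahler cone}, arXiv:2610.35510.

\bibitem[Sai1]{Sai1} M. Saito, \emph{Modules de Hodge polarisables}, Publ. Res. Inst. Math. Sci. 24 (1988).

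\bibitem[Sai2]{Sai2} M. Saito, \emph{Mixed Hodge modules}, Publ. Res. Inst. Math. Sci. 26 (1990).

\bibitem[Sal]{Sal} S. Salamon, \emph{On the cohomology of K\"ahler and hyper-K\"ahler manifolds}, Topology 35 (1996).

\bibitem[Te]{Te} C. Teleman, \emph{The quantization conjecture revisited}, Ann. of Math. 152 (2000).

\bibitem[Th]{Th} R. Thomason, \emph{Une formule de Lefschetz en K-th\'eorie \'equivariante alg\'ebrique}, Duke Math. J. 68 (1992).

\bibitem[Ti]{Ti} B. Tighe, \emph{The Looijenga--Lunts--Verbitsky algebra for primitive symplectic varieties with isolated singularities}, \'Epijournal G\'eom. Alg\'ebrique 9 (2025), Article 6.

\bibitem[XZG]{XZG} C. Xu, Z. Zhuang, H. Guenancia, \emph{Stable degeneration, non-degenerate forms, and Kaledin's conjecture}, arXiv:2606.02401.

\bibitem[Ya]{Ya} T. Yasuda, \emph{Motivic integration over Deligne--Mumford stacks}, Adv. Math. 207 (2006).

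\end{thebibliography}

\end{document}
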